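\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ran}{\operatorname{Ran}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\title{Exponentially Small Success Probability of the\\ Quantum Adiabatic Algorithm for Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum adiabatic algorithm is studied on a random $k$-SAT formula with $n$ variables and $\alpha n$ clauses. For large $k$ and $\alpha\ge 5.1\cdot 2^k/k$, we prove that it finds a satisfying assignment in time $T$ with probability at most $(1+T)^2e^{-cn}$. The bound holds for every monotone schedule, even one adapted to the formula, and it covers densities at which a classical algorithm succeeds in polynomial time. We also compute the ground state energy for large $k$, and locate an exponentially small avoided crossing as soon as $k\alpha/2^k$ exceeds $27/8$.
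\end{abstract}

\section{Introduction}

Quantum annealing, or the quantum adiabatic algorithm \cite{KN,FGGS}, is a general method for combinatorial optimization. A system is prepared in the ground state of a transverse field, and this field is slowly replaced by the cost function. By the adiabatic theorem, a sufficiently slow change leads to a minimizer. The question raised with the algorithm \cite{FGGS,FGGLLP} is whether polynomial time is slow enough for random instances of an NP-complete problem.

We answer this question in the negative for random $k$-SAT with large $k$. Given a formula with $n$ variables and about $\alpha n$ clauses, let $V(x)$ be the number of clauses violated by $x\in\{\pm1\}^n$. We regard $V$ as a multiplication operator on $\ell^2(\{\pm1\}^n)$. Let $x^i$ be $x$ with its $i$-th coordinate flipped, and put $X_i\psi(x)=\psi(x^i)$ and $X=\sum_iX_i$. The algorithm is the evolution
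\begin{equation}\label{eq:Sch}
ih\frac{d}{dt}\psi(t)=H(s(t))\psi(t),\qquad 0\le t\le1,
\end{equation}
from the constant function $\psi_0=2^{-n/2}$, where
\begin{equation}\label{eq:H}
H(s)=sW-(1-s)B,\qquad W=\nu^{-1}V,\qquad \nu=2^{-k}\alpha .
\end{equation}
Here $T=1/h$ is the running time, $s(t)$ is the schedule, and $B$ is the transverse field $X$ or a weighted version of it. With this normalization, a random assignment has $W\approx n$ and a satisfying one has $W=0$.

A time polynomial in $n$ and in the inverse spectral gap suffices to follow the ground state \cite{JRS}; see \cite{Cu} for a recent bound. Simulations on small random instances were compatible with a polynomial running time \cite{FGGLLP}. Later, non-rigorous calculations predicted exponentially small avoided crossings, caused by first-order phase transitions \cite{SKM,JKSZ} or by localization \cite{AKR}. This literature is surveyed in \cite{BFKSZ}. Note that a small gap would not by itself prove failure, since the state might leave the ground state and still end at a solution.

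Rigorous exponential lower bounds are known for specially constructed instances \cite{DMV,Re}. They are also known for cost functions without local structure, such as scrambled problems \cite{FGGN} and the random energy model \cite{AW}. For random local problems, the overlap gap property gives obstructions to shallow quantum algorithms \cite{FGG,AM}, but those arguments do not reach beyond a depth logarithmic in $n$. To our knowledge, no superpolynomial lower bound for \eqref{eq:Sch} was known for satisfiable random $k$-SAT.

On the classical side, random formulas are satisfiable up to $\alpha=2^k\log2-O(k)$ \cite{AP}. An algorithm of Coja-Oghlan \cite{Co} solves them in polynomial time up to $\alpha=(1-o(1))2^k(\log k)/k$. Low-degree polynomial algorithms fail a constant factor above this density \cite{BH}, and Walksat needs exponential time above a multiple of $2^k(\log k)^2/k$ \cite{CHH}.

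Theorem~\ref{thm:main} shows that the adiabatic algorithm needs exponential time already at $\alpha=5.1\cdot2^k/k$, which is below the reach of classical algorithms by a factor of order $\log k$. It concerns the dynamics itself and covers fast schedules as well as slow ones. Theorem~\ref{thm:gap} describes the spectrum. It gives the limiting ground state energy, and shows that a first-order transition with an exponentially small gap appears beyond $\alpha=\frac{27}{8}2^k/k$.

One step of our proof parallels the treatment of the non-adiabatic regime by Higuchi and Watanabe \cite{HW}. They consider two levels which intersect to order $m$ and are coupled with strength $\e$. Instead of following the eigenvectors, they solve the equation by successive approximations around the \emph{decoupled} evolution. They find that the state stays in its component when $\e h^{-m/(m+1)}\ll1$. The condition $\e/h\ll1$ is therefore sufficient for every order of contact, and it requires no knowledge of the crossings. We adopt this viewpoint, through Duhamel's formula, for a $2\times2$ block decomposition of $H(s)$, whose components are the assignments with few and with many violated clauses.

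The off-diagonal block is not small in norm, and three further ingredients are needed. The first is a sharp bound for the transverse field on a sublevel set of $V$. Restricted norms of this kind were used by Manai and Warzel \cite{MW} for the random energy model; we obtain ours by following the clauses violated along a random walk. The bound produces an energy barrier between the components. The second ingredient is that, below a barrier, the effective coupling $\e$ is exponentially small, as in \cite{YNL}. The third keeps the state below the barrier. The monotonicity of the mean energy under a monotone schedule was observed in \cite{Ha,Ca}. We extend it to exponential moments by a locality estimate in the spirit of \cite{AKL}. We use it forward in time from $\psi_0$ and backward in time from the good assignments. At an intermediate time the two states lie in different components.

Section~\ref{sec:results} contains the assumptions and the statements. The estimates on sublevel sets are proved in Section~\ref{sec:level}. Section~\ref{sec:conn} compares the evolution with the decoupled one and controls the energy, and Section~\ref{sec:end} combines these results. The locality estimate is in Appendix~\ref{app:loc}, and the trial states for Theorem~\ref{thm:gap} are in Appendix~\ref{app:trial}.

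\section{Results}\label{sec:results}

\subsection{Assumptions and main result}

The following three conditions are assumed throughout.

\begin{condition}\label{c1}
The formula has $M=\lceil\alpha n\rceil$ clauses. Each is a disjunction of $k$ literals, and the $kM$ literals are independent and uniform among the $2n$ possible ones.
\end{condition}

Let $d_i$ be the number of occurrences of the $i$-th variable.

\begin{condition}\label{c2}
$B=\sum_ib_iX_i$, where either $b_i=1$ for all $i$, or $b_i=nd_i/(kM)$ for all $i$.
\end{condition}

The second choice is that of \cite{FGGS}. In both cases $\|B\|=n$ and $B\psi_0=n\psi_0$.

\begin{condition}\label{c3}
The schedule $s:[0,1]\to[0,1]$ is non-decreasing.
\end{condition}

The schedule may have jumps and pauses, and it may depend on the formula in any way. We measure the density of clauses by
\[
\kappa:=k\nu=k\alpha/2^k .
\]
An event holds \emph{with high probability} (w.h.p.) if its probability over the formula tends to $1$ as $n\to\infty$, with $k$ and $\alpha$ fixed. We write $\one(\cdot)$ for spectral projections, and $\Pi_J=\one(W/n\in J)$ for an interval $J$.

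\begin{definition}
Let $\psi$ solve \eqref{eq:Sch} with $\psi(0)=\psi_0$. The success probability at level $\rho\ge0$ is
\[
P_\rho(h):=\|\Pi_{[0,\rho]}\psi(1)\|^2 .
\]
\end{definition}

In particular, $P_0(h)\le P_\rho(h)$ is the probability that a final measurement gives a satisfying assignment.

\begin{theorem}\label{thm:main}
Let $\kappa_0\ge5.1$. There exist $k_0$ and $\rho>0$, with $\rho\ge1-7/\sqrt{\kappa_0}$, for which the following holds. If $k\ge k_0$ and $\alpha\ge\kappa_02^k/k$, then there is $c>0$ such that, w.h.p.,
\[
P_\rho(h)\le(1+h^{-1})^2e^{-cn}
\]
simultaneously for all $h>0$ and all schedules.
\end{theorem}

\begin{remark}
Independent repetitions do not help: if each run costs $1+T$, the expected time to a solution is still exponential. The normalization \eqref{eq:H} is also immaterial. A Hamiltonian $p(t)V-q(t)B$ with $p,q\ge0$ and $p/q$ non-decreasing reduces to \eqref{eq:Sch} by a change of time, with $h^{-1}=\int(\nu p+q)\,dt$.
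\end{remark}

\begin{example}
Take $\alpha=\frac12\,2^k(\log k)/k$. For large $k$, the algorithm of \cite{Co} finds a satisfying assignment in polynomial time w.h.p. Since $\kappa\to\infty$ with $k$, the number $\kappa_0$ can be taken arbitrarily large. In any time $e^{o(n)}$, the adiabatic algorithm therefore leaves at least $(1-o_k(1))\nu n$ clauses violated. To leading order, this is no better than a random guess.
\end{example}

\begin{remark}
The theorem does not cover small $k$, such as $k=3$, or non-monotone protocols, such as the alternating one studied in \cite{FGG}. We do not claim that the constant $5.1$ is optimal.
\end{remark}

\subsection{Coexistence of two phases}

In this subsection $B=X$. Let $E_0(s)\le E_1(s)$ be the two lowest eigenvalues of $H(s)$. By the Perron--Frobenius theorem they are distinct for $s<1$. At $s=1$ they coincide if there are several solutions, so the gap is of interest only away from $s=1$.

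\begin{corollary}\label{cor:gap}
In the setting of Theorem~\ref{thm:main}, there is $c>0$ such that, w.h.p., either the formula is unsatisfiable or
\[
\min_{0\le s\le1-\rho/4}\bigl(E_1(s)-E_0(s)\bigr)\le e^{-cn}.
\]
\end{corollary}

For fixed $\kappa$ we can say where an avoided crossing occurs. Put
\[
\beta_\kappa(w)=\exp\left(-\kappa(1-\sqrt w)^2\right)\quad(0\le w\le1),\qquad \beta_\kappa(w)=1\quad(w>1),
\]
and
\[
f_s(w)=sw-(1-s)\beta_\kappa(w),\qquad \mathcal E(s)=\min_{w\ge0}f_s(w).
\]

\begin{theorem}\label{thm:gap}
Fix $\kappa>0$ and $\delta>0$, and let $\alpha=\kappa2^k/k$ with $k$ sufficiently large.
\begin{enumerate}
\item[{\rm(a)}] W.h.p., $|E_0(s)/n-\mathcal E(s)|\le\delta$ for all $s\in[0,1]$.
\item[{\rm(b)}] If $\kappa\le27/8$, then $\mathcal E$ is differentiable on $(0,1)$.
\item[{\rm(c)}] If $\kappa>27/8$, then $\mathcal E'$ has a jump at a point $s_c=s_c(\kappa)\in(0,1)$, and there is $c>0$ such that, w.h.p.,
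\[
\min_{|s-s_c|\le\delta}\bigl(E_1(s)-E_0(s)\bigr)\le e^{-cn}.
\]
\end{enumerate}
\end{theorem}

In the proofs, $n$ is always large. Unless stated otherwise, the positive constants $c$ and $C$ may depend on $k$, $\alpha$ and the other fixed parameters. They never depend on $n$, $h$, the formula or the schedule.

\section{Estimates on sublevel sets}\label{sec:level}

\subsection{Norm of the transverse field}

\begin{proposition}\label{prop:norm}
Let $\kappa_0>0$, $0<w<1$ and $\delta>0$. There is $k_0$ such that, for $k\ge k_0$ and $\kappa\ge\kappa_0$, w.h.p.
\[
\|\Pi_{[0,w]}B\,\Pi_{[0,w]}\|\le(\beta_{\kappa_0}(w)+\delta)\,n .
\]
\end{proposition}

We deduce this from a lemma on the simple random walk $x_0,x_1,\dots$ on $\{\pm1\}^n$. The point $x_0$ is uniform, and $x_u$ is obtained from $x_{u-1}$ by flipping a uniform coordinate $i_u$. The walk is independent of the formula.

\begin{lemma}\label{lem:walk}
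Let $\kappa_0>0$, $0<w<1$ and $0<\lambda<(1-\sqrt w)^2$. There is $\epsilon>0$ with the following property. For each integer $N\ge1$ there is $k_0$ such that, for $k\ge k_0$, $\kappa\ge\kappa_0$ and $\ell=N\lfloor\epsilon n\rfloor$,
\[
\PP\bigl(W(x_u)\le wn\ \text{ for all }\ 0\le u\le\ell\bigr)\le2^Ne^{-\kappa_0\lambda\ell}.
\]
The probability is over both the walk and the formula.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Put $\theta=w^{-1/2}-1$, so that $\frac{\theta}{1+\theta}-\theta w=(1-\sqrt w)^2$. Choose $\eta\in(0,1/6)$ and then $\epsilon\in(0,1/2)$ such that
\begin{equation}\label{eq:par}
(1-6\eta)\Bigl(\frac{\theta}{1+\theta}-\eta\Bigr)-\theta w\ge\lambda,\qquad
2(2\epsilon)^{\eta/2}<e^{-\kappa_0\lambda}.
\end{equation}
Let $r=\lfloor\epsilon n\rfloor$, and let $d(\cdot,\cdot)$ be the Hamming distance. For $1\le j\le N$, the $j$-th block consists of the times $(j-1)r<u\le jr$. We call it \emph{good} if
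\[
d(x_{jr},x_v)>(1-\eta)r\qquad\text{for all }v\le(j-1)r .
\]

\emph{Step 1: bad blocks are rare.} Suppose that this inequality fails for some $v$. Then the walk stays within distance $2r$ of $x_v$ during the block, and at least $\eta r/2$ of its $r$ steps decrease the distance to $x_v$. From a point within distance $2r$, such a step has probability at most $2\epsilon$. Given the walk up to time $(j-1)r$, the block is thus bad with probability at most
\begin{equation}\label{eq:bad}
(\ell+1)\,2^r(2\epsilon)^{\eta r/2}\le e^{-\kappa_0\lambda r}.
\end{equation}

\emph{Step 2: a single clause.} Fix a walk with $G$ good blocks. In a good block, more than $(1-\eta)r$ coordinates are flipped an odd number of times. There are only $r$ flips, so more than $(1-3\eta/2)r$ coordinates are flipped exactly once. We call a time $u$ in the good block $j$ \emph{regular} if $i_u$ is such a coordinate and
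\[
(j-1)r+2\eta r\le u\le jr-\eta r .
\]
Each good block has at least $(1-5\eta)r$ regular times. For each of them, the triangle inequality gives
\begin{equation}\label{eq:far}
d(x_u,x_v)>\eta r\qquad\text{for all }v\le(j-1)r .
\end{equation}

Take one random clause, and let $Y$ be the number of times in good blocks at which the walk violates it. For a regular time $u$, let $\mathcal A_u$ be the event that $x_u$ violates the clause and that the variable $i_u$ occurs in it exactly once. Then
\[
\PP(\mathcal A_u)=2^{-k}\,\frac kn\Bigl(1-\frac1n\Bigr)^{k-1}.
\]
Given $\mathcal A_u$, the other $k-1$ variables of the clause are independent and uniform among those different from $i_u$.

We claim that, given $\mathcal A_u$, the time $u$ is likely to be the first violation. The literal of $i_u$ satisfies the clause at all times $(j-1)r\le v<u$. Cover $[0,(j-1)r]$ by at most $3N/\eta$ intervals of length at most $\eta r/2$. By \eqref{eq:far}, for each interval there are at least $\eta r/2$ coordinates in which the walk differs from $x_u$ throughout that interval. The clause can be violated there only if it avoids these coordinates. Hence the conditional probability of an earlier violation is at most
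\begin{equation}\label{eq:early}
3N\eta^{-1}(1-\eta\epsilon/3)^{k-1}.
\end{equation}

After time $u$, the clause stays violated for $v\le\eta r$ further steps if its other variables avoid the coordinates flipped in those steps. Thus $\PP(Y>v\mid\mathcal A_u)\ge(1-\frac{v}{n-1})^{k-1}$, and
\begin{equation}\label{eq:life}
\E\bigl[1-e^{-\theta kY/n}\mid\mathcal A_u\bigr]\ge\int_0^{\eta\epsilon k}\theta e^{-\theta y}\Bigl(1-\frac yk\Bigr)^{k-1}dy-o(1)
\end{equation}
as $n\to\infty$, uniformly in the walk. As $k\to\infty$, the integral tends to $\theta/(1+\theta)$ and \eqref{eq:early} tends to zero. We now sum over the disjoint events that a given regular time is the first violation. For $k\ge k_0$, with $k_0$ independent of $\kappa$, this gives
\[
\E\bigl[1-e^{-\theta kY/n}\bigr]\ge(1-6\eta)\,Gr\,2^{-k}\,\frac kn\Bigl(\frac{\theta}{1+\theta}-\eta\Bigr).
\]

\emph{Step 3: all clauses.} If $W\le wn$ along the walk, then the sum of the $M$ independent copies of $Y$ is at most $Gr\,w\nu n$. By Markov's inequality and \eqref{eq:par}, this has probability at most
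\[
e^{\theta\kappa wGr}\bigl(\E e^{-\theta kY/n}\bigr)^M\le e^{-\kappa\lambda Gr}\le e^{-\kappa_0\lambda Gr}.
\]
By \eqref{eq:bad}, a prescribed set of $N-G$ blocks is bad with probability at most $e^{-\kappa_0\lambda(N-G)r}$. Summing over the $2^N$ patterns of good and bad blocks proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Choose $\lambda$, and then $N$, so that
\[
3^{1/(\epsilon N)}e^{-\kappa_0\lambda}<\beta_{\kappa_0}(w)+\delta/2 .
\]
The symmetric matrix $A=\Pi_{[0,w]}X\Pi_{[0,w]}$ is the adjacency matrix of the set $\{W\le wn\}$. Hence $\|A\|^\ell$ is at most the number of walks of length $\ell$ in this set. By the lemma, the expectation of this number is at most $2^{n+N}n^\ell e^{-\kappa_0\lambda\ell}$. Markov's inequality gives $\|A\|\le3^{n/\ell}e^{-\kappa_0\lambda}n$ w.h.p. Finally, $\|B-X\|\le\delta n/2$ for large $k$ by \eqref{eq:deg}, since $k\alpha\ge\kappa_02^k$.
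\end{proof}

\subsection{Linear operator inequalities}

The energy will be controlled through linear inequalities between $B$ and $W$.

\begin{definition}
A point $(\xi,w)\in\mathbb R^2$ is an \emph{upper pivot} (resp.\ a \emph{lower pivot}) if there is a constant $\gamma>0$ such that, w.h.p., the operator
\begin{equation}\label{eq:L}
L=(B-\xi n)+\gamma(W-wn)
\end{equation}
is non-positive (resp.\ non-negative).
\end{definition}

\begin{proposition}\label{prop:pivot}
Let $0<\epsilon<1$.
\begin{enumerate}
\item[{\rm(a)}] There is an upper pivot $(\xi,1+2\epsilon)$ with $1-\epsilon\le\xi<1$.
\item[{\rm(b)}] For every $w>0$, the point $(-1-\epsilon,w)$ is a lower pivot.
\item[{\rm(c)}] If $k$ is large and $\kappa\ge5.1$, then $(-0.007,\,5\cdot10^{-14})$ is a lower pivot.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $v_a$ be the indicator that the clause $a$ is violated, and let $\bar v_a$ be its mean over all assignments. Let $\pi_a$ be the product of the projections $(1+X_i)/2$ over the variables of $a$. Then
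\[
\pi_av_a\pi_a=\bar v_a\pi_a,\qquad 1-\pi_a\le\sum_{i\in a}(1-X_i)/2 .
\]
By the Cauchy--Schwarz inequality,
\[
v_a\le(1+\epsilon/2)\bar v_a+(1+2/\epsilon)(1-\pi_a).
\]
The law of large numbers gives $\sum_a\bar v_a=\nu n+o(n)$ w.h.p., so that
\[
W\le(1+2\epsilon/3)n+C\sum_id_i(1-X_i).
\]
For the weighted field, the last sum equals $(kM/n)(n-B)$. For $B=X$, it is at most $D(n-B)+2\sum_{d_i>D}d_i$ for any $D$. By \eqref{eq:deg}, the second term is an arbitrarily small multiple of $n$ when the constant $D$ is large. In both cases
\[
W\le(1+\epsilon)n+K(n-B)
\]
with a constant $K\ge1$. Take $\gamma=1/K$ and $\xi=1-\epsilon/K$.

(b) With $\gamma=\epsilon/w$, we have $L=B+n+\gamma W\ge0$.

(c) Let $\Pi=\Pi_{[0,10^{-6}]}$. Since $\beta_{5.1}(10^{-6})=0.00615\ldots$, Proposition~\ref{prop:norm} gives $\|\Pi B\Pi\|\le0.0062\,n$. For a unit vector $\phi$, put $y=\|(1-\Pi)\phi\|$. Then $y^2\le10^6\langle\phi,W\phi\rangle/n$, and
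\[
-\langle\phi,B\phi\rangle/n\le0.0062+2y+y^2\le0.0065+10^4y^2 .
\]
Thus $B+0.0065\,n+10^{10}W\ge0$, which is the claim with $\gamma=10^{10}$.
\end{proof}

\section{Connection formulas}\label{sec:conn}

This section is deterministic. We fix a formula which satisfies \eqref{eq:deg}, \eqref{eq:loc} and the inequalities for the pivots in use. We also assume that the schedule is smooth, with $s(0)=0$ and $s(1)=1$. This is no restriction for Theorem~\ref{thm:main}: such schedules are $L^1$-dense among those of Condition~\ref{c3}, and $\psi(1)$ depends continuously on $s\in L^1$.

\subsection{Across the barrier}

Let $I\subset(0,1)$ be a compact interval of positive length, with midpoint $w_*$. Put $Q=\Pi_{[0,w_*]}$ and $Q^\perp=1-Q$, and decompose
\[
H(s)=H^0(s)+R(s),\qquad H^0(s)=QH(s)Q+Q^\perp H(s)Q^\perp .
\]
Let $U^0(t,t')$ be the propagator of \eqref{eq:Sch} with $H$ replaced by $H^0$. We call a function $E:[0,1]\to[-2,2]$ a \emph{barrier} on $I$ if
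\begin{equation}\label{eq:barrier}
\Pi_IH(s)\Pi_I\ge E(s)n\,\Pi_I\qquad(0\le s\le1).
\end{equation}

\begin{theorem}\label{thm:conn}
For each $\delta>0$ there is $c>0$ with the following property. Let $E$ be a barrier on $I$, and let $\psi$ be a normalized solution of \eqref{eq:Sch} such that
\[
\bigl\|\one\bigl(H(s(t))>(E(s(t))-\delta)n\bigr)\psi(t)\bigr\|\le e^{-\delta n}\qquad(t_1\le t\le t_2).
\]
Then
\[
\|\psi(t_2)-U^0(t_2,t_1)\psi(t_1)\|\le h^{-1}e^{-cn}.
\]
In particular, $\|Q\psi\|$ and $\|Q^\perp\psi\|$ change by at most $h^{-1}e^{-cn}$ between $t_1$ and $t_2$.
\end{theorem}

The small coupling constant of the two-level problem is replaced by the following bound.

\begin{lemma}\label{lem:tunnel}
For each $\delta>0$ there is $c>0$ such that, for every barrier $E$, every $s$ and both $G=H(s)$ and $G=H^0(s)$,
\[
\bigl\|R(s)\,\one\bigl(G\le(E(s)-\delta)n\bigr)\bigr\|\le e^{-cn}.
\]
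\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tunnel}]
Let $I'$ be the middle half of $I$. A flip of $x_i$ changes $V$ by at most $d_i=O(\log n)$. Hence $R=R\,\Pi_{I'}$, and $\|R\|\le n$. After taking adjoints, it suffices to show that $\one(G\le(E-\delta)n)\phi$ is exponentially small for every unit vector $\phi\in\Ran\Pi_{I'}$.

Put $\phi(\tau)=e^{-\tau(G-En)}\phi$ and $F(x)=\operatorname{dist}(V(x),\nu nI')$. Since $|F(x^i)-F(x)|\le d_i$, the bound \eqref{eq:deg} gives
\[
\|e^F(G-En)e^{-F}\|\le\|W\|+2n+\sum_ib_ie^{d_i}\le C_1n .
\]
The function $F$ vanishes on the support of $\phi$, and $F\ge c_1n$ where $W/n\notin I$. Therefore
\[
\|(1-\Pi_I)\phi(\tau)\|\le e^{C_1\tau n-c_1n}\le e^{-c_1n/2}\qquad\text{for }0\le\tau\le\tau_0:=\frac{c_1}{2C_1}.
\]
The other part of $\phi(\tau)$ satisfies
\[
\frac{d}{d\tau}\Pi_I\phi(\tau)=-\Pi_I(G-En)\Pi_I\phi(\tau)-\Pi_IG(1-\Pi_I)\phi(\tau).
\]
The operator $\Pi_I(G-En)\Pi_I$ is non-negative by \eqref{eq:barrier}. This holds also for $G=H^0$, because $Q$ commutes with $\Pi_I$. It follows that $\|\phi(\tau_0)\|\le1+Cne^{-c_1n/2}\le2$. The spectral theorem now gives
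\[
\|\one(G\le(E-\delta)n)\phi\|\le2e^{-\tau_0\delta n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
We write \eqref{eq:Sch} as an integral equation around the decoupled evolution:
\[
\psi(t_2)=U^0(t_2,t_1)\psi(t_1)-\frac ih\int_{t_1}^{t_2}U^0(t_2,t)R(s(t))\psi(t)\,dt .
\]
By the lemma and the hypothesis, $\|R(s(t))\psi(t)\|\le e^{-cn}+ne^{-\delta n}$. Since $U^0$ is unitary and commutes with $Q$, both assertions follow, with a smaller $c$.
\end{proof}

\subsection{Along the schedule}

We next verify the hypothesis of Theorem~\ref{thm:conn}. The error in the following estimate comes only from the variation of $s$, so it does not grow with the running time.

\begin{proposition}\label{prop:energy}
Let $\psi$ be a normalized solution of \eqref{eq:Sch}, and assume one of the following.
\begin{enumerate}
\item[{\rm(a)}] $(\xi,w)$ is an upper pivot with $\xi<1$, and $\psi(0)=\psi_0$.
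\item[{\rm(b)}] $(\xi,w)$ is a lower pivot, and $\psi(1)\in\Ran\Pi_{[0,\rho]}$ for a fixed $\rho<w$.
\end{enumerate}
Then, for all $t\in[0,1]$ and with $s=s(t)$,
\[
\bigl\|\one\bigl(H(s)>(sw-(1-s)\xi)n\bigr)\psi(t)\bigr\|\le e^{-cn}.
\]
\end{proposition}

\begin{proof}
Let $L$ and $\gamma$ be as in \eqref{eq:L}, and put $p(s)=s+\gamma(1-s)\ge\min(1,\gamma)$. Define
\[
K(s):=\frac{H(s)-(sw-(1-s)\xi)n}{p(s)}=W-wn-\frac{1-s}{p(s)}\,L .
\]
Then $K'(s)=p(s)^{-2}L$. For a small constant $\theta>0$, let
\[
m(t)=\langle\psi(t),e^{\theta K(s(t))}\psi(t)\rangle .
\]
Since $K(s)$ commutes with $H(s)$, the terms containing $h$ cancel in the derivative of $m$. With $\chi=e^{\theta K/2}\psi$, we obtain
\[
m'(t)=\frac{\theta s'(t)}{p(s)^2}\int_{-1/2}^{1/2}\langle\chi,e^{u\theta K}Le^{-u\theta K}\chi\rangle\,du .
\]
By \eqref{eq:loc}, the operator in the integral differs from $L$ by at most $C\theta n$ in norm. Hence $m'\le C\theta^2ns'm$ in case (a), and $m'\ge-C\theta^2ns'm$ in case (b).

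In case (a), $K(0)\psi_0=-\gamma^{-1}(1-\xi)n\psi_0$, so $m(0)\le e^{-c_1\theta n}$. In case (b), $K(1)=W-wn$, so $m(1)\le e^{-c_1\theta n}$. Here $c_1>0$ does not depend on $\theta$. Integrating forward in the first case and backward in the second, we find
\[
\|\one(K(s(t))>0)\psi(t)\|^2\le m(t)\le e^{(C\theta^2-c_1\theta)n}.
\]
A sufficiently small $\theta$ gives the result.
\end{proof}

\section{End of the proofs}\label{sec:end}

\subsection{Proof of Theorem~\ref{thm:main}}

We first choose a barrier $E$ on an interval $I$, an upper pivot $(\xi_+,w_+)$, a lower pivot $(\xi_-,w_-)$, a level $\rho<\min(w_-,w_*)$ and a point $s_*\in(0,1)$. With $E_\pm(s)=sw_\pm-(1-s)\xi_\pm$, we require
\begin{equation}\label{eq:order}
E_+(s)<E(s)\quad\text{on }[0,s_*],\qquad E_-(s)<E(s)\quad\text{on }[s_*,1].
\end{equation}
The upper pivot is that of Proposition~\ref{prop:pivot}(a), with $\epsilon$ small. It satisfies $E_+(s)\le2s-1+2\epsilon$.

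\emph{Case $5.1\le\kappa_0\le49$.} Take $I=[0.111,1/9]$. Since $\beta_{5.1}(1/9)=0.1036\ldots$, Proposition~\ref{prop:norm} shows that
\[
E(s)=0.111\,s-0.104\,(1-s)
\]
is a barrier w.h.p. Take the lower pivot of Proposition~\ref{prop:pivot}(c), and $\rho=w_-/2$. Then
\[
E-E_+\ge0.896-1.785\,s-2\epsilon,\qquad E-E_-\ge0.222\,s-0.111-w_- .
\]
So \eqref{eq:order} holds with $s_*=0.501$.

\emph{Case $\kappa_0>49$.} Put $y=\kappa_0^{-1/2}$ and $I=[1-2y,(1-y)^2]$. Since $\beta_{\kappa_0}((1-y)^2)=e^{-1}<0.37$, the function
\[
E(s)=(1-2y)s-0.37\,(1-s)
\]
is a barrier w.h.p. Take the lower pivot $(-1-\epsilon,1-6.9y)$, and $\rho=1-7y$. Then
\[
E-E_+\ge0.63\,(1-s)-2ys-2\epsilon,\qquad E-E_-\ge4.9\,ys-1.37\,(1-s)-\epsilon .
\]
So \eqref{eq:order} holds with $s_*$ defined by $ys_*=0.3\,(1-s_*)$.

In both cases, the required size of $k$ depends only on $\kappa_0$. The expectation of $\|Q\psi_0\|^2$ is the probability that a binomial variable with parameters $M$ and $2^{-k}$ is at most $w_*\nu n$. Since $w_*<1$, the Chernoff bound and Markov's inequality give $\|Q\psi_0\|\le e^{-cn}$ w.h.p. We have imposed finitely many events, all of which concern the formula alone. Fix a formula for which they hold.

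Choose $t_*$ with $s(t_*)=s_*$. Let $\psi$ be the solution with $\psi(0)=\psi_0$, and let $\varphi$ be any normalized solution with $\varphi(1)\in\Ran\Pi_{[0,\rho]}$. By \eqref{eq:order} and Proposition~\ref{prop:energy}, there is a constant $\delta>0$ for which Theorem~\ref{thm:conn} applies to $\psi$ on $[0,t_*]$ and to $\varphi$ on $[t_*,1]$. Since $Q^\perp\varphi(1)=0$, we get
\[
\|Q\psi(t_*)\|\le(1+h^{-1})e^{-cn},\qquad\|Q^\perp\varphi(t_*)\|\le h^{-1}e^{-cn}.
\]
The inner product of two solutions is constant in time. Hence
\[
|\langle\varphi(1),\psi(1)\rangle|=|\langle\varphi(t_*),\psi(t_*)\rangle|\le2(1+h^{-1})e^{-cn}.
\]
The supremum of the left-hand side over $\varphi$ is $P_\rho(h)^{1/2}$. This proves the theorem.\hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $s_1=1-\rho/4$, let $\phi$ be the normalized ground state of $H(s_1)$, and let $g\le2$ be the minimal gap on $[0,s_1]$. Testing $H(s_1)$ on a satisfying assignment gives $E_0(s_1)\le0$. Hence
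\[
\langle\phi,W\phi\rangle\le(1-s_1)n/s_1\le\rho n/3,
\]
and $\|\Pi_{[0,\rho]}\phi\|^2\ge2/3$.

Take the schedule $s(t)=s_1t$. By the adiabatic theorem in the form \cite[Theorem 3]{JRS}, the distance from $\psi(1)$ to $\mathbb C\phi$ is at most
\[
h\bigl(2\|H'\|g^{-2}+7\|H'\|^2g^{-3}\bigr),\qquad \|H'\|=\|W+B\|\le Cn .
\]
Thus $P_\rho(h)\ge1/4$ when $h$ is a small constant times $g^3/n^2$. By Theorem~\ref{thm:main}, $g$ must be exponentially small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

\subsubsection{Energy of a component}

For an interval $J$, let $E_J(s)$ be the lowest eigenvalue of $\Pi_JH(s)\Pi_J$ on $\Ran\Pi_J$. Part (a) is the case $J=[0,\infty)$ of the following lemma.

\begin{lemma}\label{lem:EJ}
Let $J\subset[0,\infty)$ be an interval whose interior meets $(0,1)$, and let $\delta'>0$. For large $k$, w.h.p., $|E_J(s)/n-\inf_Jf_s|\le\delta'$ for all $s\in[0,1]$.
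\end{lemma}

\begin{proof}
The function $f_s$ is non-decreasing on $[1,\infty)$. Its infimum over $J$ is therefore approximated, uniformly in $s$, by its values at finitely many points of $(0,1)$ interior to $J$. The trial states of Proposition~\ref{prop:trial} at these points give the upper bound.

For the lower bound, fix a small $\eta>0$. Cut the range of $W/n$ at the points of $u+\eta\mathbb Z$, and let $H_u$ be the block diagonal part of $\Pi_JH(s)\Pi_J$ for this partition. Apply Proposition~\ref{prop:norm} at the points of $\eta\mathbb Z\cap(0,1)$, and recall that $\|X\|=n$. On a block which contains a level $w\in J$, we obtain
\[
H_u/n\ge s(w-\eta)-(1-s)\bigl(\beta_\kappa(w+2\eta)+\eta\bigr)\ge\inf_Jf_s-\delta'/2,
\]
by the uniform continuity of $\beta_\kappa$.

Now average over $u\in[0,\eta)$. The assignments $x$ and $x^i$ lie in different blocks for a fraction at most $d_i/(\nu\eta n)$ of the values of $u$. The average of $H_u$ thus differs from $\Pi_JH(s)\Pi_J$ by at most $\sum_id_i/(\nu\eta n)=O(1)$ in norm. This gives the lower bound.
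\end{proof}

\subsubsection{The avoided crossing}

With $q=\sqrt w\in(0,1)$, we have
\[
\beta_\kappa'(w)=\kappa\,\frac{1-q}{q}\,e^{-\kappa(1-q)^2},\qquad
\frac{d}{dq}\log\beta_\kappa'(q^2)=\frac{2\kappa q(1-q)^2-1}{q(1-q)} .
\]
The maximum of $q(1-q)^2$ is $4/27$. For $\kappa\le27/8$, the function $\beta_\kappa$ is therefore strictly concave on $[0,1]$. Then $f_s$ has a unique minimizer for $0<s<1$, which implies (b).

Let $\kappa>27/8$. Then $\beta_\kappa$ is not concave. Let $(w_1,w_2)$ be a maximal interval on which it lies strictly below its least concave majorant on $[0,1]$. The majorant is affine there, with a slope $\sigma_c>0$. Since $\beta_\kappa'(0+)=\infty$ and $\beta_\kappa'(1)=0$, we have $0<w_1<w_2<1$.

Define $s_c$ by $s_c/(1-s_c)=\sigma_c$. The function $f_{s_c}$ attains its minimum at $w_1$ and $w_2$, and is strictly larger between them. As $\partial_sf_s(w)=w+\beta_\kappa(w)$ takes different values at these two points, $\mathcal E'$ jumps at $s_c$.

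Choose a compact interval $I\subset(w_1,w_2)$ with midpoint $w_*$, and put $J_1=[0,w_*]$ and $J_2=(w_*,\infty)$. The identity
\[
\frac{f_s(w)}{1-s}=\frac{f_{s_c}(w)}{1-s_c}+\Bigl(\frac{s}{1-s}-\sigma_c\Bigr)w
\]
shows that $\inf_{J_1}f_s-\inf_{J_2}f_s$ is positive for $s<s_c$ and negative for $s_c<s<1$. We may decrease $\delta$ so that $[s_c-\delta,s_c+\delta]\subset(0,1)$, and so that $\inf_If_s>\mathcal E(s)$ on this interval.

Apply Lemma~\ref{lem:EJ} to $J_1$, $J_2$ and $I$, with $\delta'$ small. By continuity, there is $s_0\in(s_c-\delta,s_c+\delta)$ at which the lowest levels of the two components cross:
\[
E_{J_1}(s_0)=E_{J_2}(s_0)=:E_\times .
\]
Moreover, $E(s)=\inf_If_s-\delta'$ is a barrier on $I$, and $E_\times\le(E(s_0)-\delta')n$.

The lowest eigenvalue of $H^0(s_0)$ is $E_\times$, with multiplicity at least two. By Lemma~\ref{lem:tunnel}, the restriction of $R(s_0)$ to its eigenspace has norm at most $e^{-cn}$. The min-max principle gives $E_1(s_0)\le E_\times+e^{-cn}$.

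Since $E_0(s_0)\le E_\times$, the same lemma applies to the normalized ground state $\phi$ of $H(s_0)$. Hence
\[
E_0(s_0)=\langle\phi,H^0(s_0)\phi\rangle+\langle\phi,R(s_0)\phi\rangle\ge E_\times-e^{-cn}.
\]
This proves (c).\hfill$\Box$

\appendix

\section{Locality of the Hamiltonian}\label{app:loc}

Any two of the degrees $d_i$ are asymptotically independent Poisson variables of mean $k\alpha$, and their exponential moments are bounded in $n$. By Chebyshev's inequality, $n^{-1}\sum_if(d_i)$ converges in probability to the Poisson mean of $f$, for every $f$ of at most exponential growth. In particular, w.h.p.,
\begin{equation}\label{eq:deg}
\sum_ie^{2d_i}\le Cn,\qquad\|B-X\|\le\sum_i|b_i-1|\le\frac{2n}{\sqrt{k\alpha}} .
\end{equation}
Since the degrees are not bounded, we give a proof of the locality estimate.

\begin{proposition}\label{prop:loc}
W.h.p., for all $s\in[0,1]$, all complex $z$ with $|z|\le c$, and $Y\in\{B,W\}$,
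\begin{equation}\label{eq:loc}
\|e^{zH(s)}Ye^{-zH(s)}-Y\|\le C|z|n .
\end{equation}
\end{proposition}

Call two clauses adjacent if they share a variable, and let $\mathcal N_j$ be the number of connected sets of $j$ clauses.

\begin{lemma}\label{lem:count}
W.h.p., $\mathcal N_j\le C^jn$ for all $j\ge1$.
\end{lemma}

\begin{proof}
A random clause is adjacent to a given one with probability at most $k^2/n$. Summing over spanning trees and removing leaves one at a time, we get
\[
\E\mathcal N_j\le\binom Mj j^{j-2}(k^2/n)^{j-1}\le C_1^jn .
\]
By Markov's inequality, $\mathcal N_j\le(2C_1)^jn$ for all $j>j_0$, except with probability at most $2^{-j_0}$.

Disjoint sets of clauses are independent, and two overlapping connected sets have a connected union. Thus $\operatorname{Var}\mathcal N_j=O(n)$ for each fixed $j$. By Chebyshev's inequality, the same bound on $\mathcal N_j$ holds w.h.p.\ for $j\le j_0$. Since $j_0$ is arbitrary, the lemma follows.
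\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
For both choices of $B$, we can write $H(s)=\sum_ag_a+\sum_ig_i'$. Here $g_a$ acts on the variables of the clause $a$, the term $g_i'$ acts on the variable $i$, and all terms have norm at most $C$. (The weighted field is distributed among the $g_a$.) The operator $Y$ has a decomposition of the same kind. Let $y$ be one of its terms.

For a set $S$ of $j$ clauses, put $H_S=\sum_{a\in S}g_a+\sum_ig_i'$ and
\[
D_S(z)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\,e^{zH_{S'}}\,y\,e^{-zH_{S'}} .
\]
Then $e^{zH}ye^{-zH}=\sum_SD_S(z)$. The function $D_S$ collects those terms of the commutator series in which exactly the clauses of $S$ appear. It therefore vanishes to order at least $j$ at $z=0$. It is identically zero unless $S$, together with the support of $y$, is connected.

The terms $g_i'$ outside the at most $k(j+1)$ variables of $S$ and $y$ cancel in each conjugation. Hence $\|D_S(z)\|\le C^{j+1}$ for $|z|=1$. The Schwarz lemma gives $\|D_S(z)\|\le C^{j+1}|z|^j$ for $|z|\le1$.

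By Lemma~\ref{lem:count}, at most $C^{j+1}n$ pairs $(y,S)$ with $|S|=j$ contribute. Summing over $j$, we get $\|e^{zH}Ye^{-zH}\|\le Cn$ on a fixed disc around $0$. A second application of the Schwarz lemma gives \eqref{eq:loc}.
\end{proof}

\section{Trial states}\label{app:trial}

The following proposition shows that Proposition~\ref{prop:norm} is sharp.

\begin{proposition}\label{prop:trial}
Fix $\kappa>0$, $0<w<1$ and $\delta>0$. For large $k$, w.h.p., there is a unit vector $\phi\in\Ran\Pi_{[w-\delta,w+\delta]}$ with $\langle\phi,X\phi\rangle\ge(\beta_\kappa(w)-2\delta)n$.
\end{proposition}

We use the square root of a Gibbs measure, with partition function $Z=\sum_xw^{V(x)}$. The next lemma combines a second moment bound with concentration, following Frieze \cite{Fri}. The proposition then follows by the planting argument of \cite{AC}.

\begin{lemma}\label{lem:Z}
For large $k$, w.h.p., $Z\ge e^{-n/k^3}\,\E Z$.
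\end{lemma}

\begin{proof}
Two assignments which agree in a fraction $\frac12+y$ of the coordinates both violate a random clause with probability $2^{-k}(\frac12+y)^k$. The proportion of such pairs is at most $e^{-2ny^2}$. Hence
\[
\frac{\E Z^2}{(\E Z)^2}\le3(n+1)\max_{|y|\le1/2}\exp\Bigl(n\Bigl[-2y^2+2\nu\bigl((\tfrac12+y)^k-2^{-k}\bigr)_+\Bigr]\Bigr).
\]
The expression in square brackets is non-positive for $y\le0$. It is also non-positive for $y\ge0.05$, since $\nu=\kappa/k$ is small. In between, it is at most
\[
-2y^2+2\kappa(0.55)^{k-1}y\le\tfrac12\,3^{-k}
\]
for large $k$. The Paley--Zygmund inequality gives $\PP(Z\ge\E Z/2)\ge\exp(-3^{-k}n)$.

Changing one clause changes $\log Z$ by at most $|\log w|$. By the bounded differences inequality, for large $k$,
\[
\PP\bigl(|\log Z-\E\log Z|>n/k^4\bigr)\le\exp(-k^{-8}2^{-k}n)<\exp(-3^{-k}n).
\]
Comparing the two probabilities, we get $\E\log Z\ge\log(\E Z/2)-n/k^4$. The concentration bound then proves the lemma.
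\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
In this proof the constants do not depend on $k$. Put $\phi_0(x)=Z^{-1/2}w^{V(x)/2}$ and, for a constant $K$,
\[
F(x)=\sum_i\min\bigl(w^{(V(x^i)-V(x))/2},K\bigr).
\]
Then $\langle\phi_0,X\phi_0\rangle\ge\sum_x\phi_0(x)^2F(x)$. Call $x$ \emph{atypical} if $|W(x)-wn|>\delta n$ or $F(x)<(\beta_\kappa(w)-\delta)n$.

Fix $x$, and let $\PP_x$ be the law of the formula weighted by $w^{V(x)}/\E w^{V(x)}$. The clauses remain independent under $\PP_x$. Put $\kappa'=\kappa/(1-(1-w)2^{-k})$. The variable $V(x)$ is binomial with mean $w\kappa'n/k+O(1)$. By the Chernoff bound, the first condition for being atypical has probability at most $e^{-cn/k}$.

As $n\to\infty$, the difference $V(x^i)-V(x)$ converges in law to $S-U$, where $S$ and $U$ are independent Poisson variables of means $\kappa'$ and $w\kappa'$. We have
\[
\E w^{(S-U)/2}=\beta_{\kappa'}(w).
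\]
So, if $K$ and then $k$ are large, the mean of $F(x)$ under $\PP_x$ is at least $(\beta_\kappa(w)-\delta/2)n$.

A clause affects $F(x)$ only if it is violated by $x$ or by a neighbor of $x$. This has probability at most $2(k+1)2^{-k}$, and the clause then changes $F(x)$ by at most $kK$. The martingale which exposes the clauses one at a time thus has increments bounded by $A=2kK$, and total conditional variance at most $\sigma^2=Ck^2n$. By Freedman's inequality \cite{Fre}, a deviation of size $y$ has probability at most $2\exp(-y^2/(2\sigma^2+2Ay))$. Taking $y=\delta n/2$, we conclude that
\[
\PP_x(x\text{ is atypical})\le e^{-cn/k^2}.
\]

The expectation of $\sum_{x\text{ atypical}}w^{V(x)}$ is therefore at most $e^{-cn/k^2}\E Z$. By Markov's inequality and Lemma~\ref{lem:Z}, for large $k$ the weight of the atypical assignments under $\phi_0^2$ is $o(1)$ w.h.p. The normalization of $\Pi_{[w-\delta,w+\delta]}\phi_0$ has the required properties.
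\end{proof}

\end{document}
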